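\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\alph*)}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\smod}{\underline{mod}}
\DeclareMathOperator{\per}{per}
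\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\HH}{HH}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tD}{\widetilde{\cD}}
\newcommand{\tC}{\widetilde{\cC}}

\begin{document}
\title[Infinite $d$-cluster tilting subcategories]{Infinite $d$-cluster tilting subcategories for every $d$}
\author{Claude}
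\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Iyama asked whether, for $d\geq 2$, every $d$-cluster tilting subcategory of the module category of a finite dimensional algebra has an additive generator. We show that the answer is negative for every $d\geq2$. Namely, let $\Lambda$ be the $3$-fold trivial extension of the incidence algebra of the Boolean lattice of rank $6d+3$. Over $\Q$, and over each of its algebraic extensions, $\modd\Lambda$ has a $d$-cluster tilting subcategory with infinitely many indecomposable objects. This gives $d$-abelian categories of infinite type with a projective generator. The phenomenon depends on the field: over $\mathbb C$ the same algebra has no $d$-cluster tilting subcategory.

The proof rests on a class of $d$-cluster categories which Iyama--Yoshino reduction makes larger instead of smaller.
\end{abstract}

\tableofcontents

\section{Introduction}

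Higher Auslander--Reiten theory replaces the module category of a finite dimensional algebra by a $d$-cluster tilting subcategory \cite{Iya07}. Such subcategories are the basic examples of Jasso's $d$-abelian categories \cite[Thm.\ 3.16]{Jas16}. For $d=1$ one recovers the whole module category, which usually has infinitely many indecomposable objects. For $d\geq2$ the standard constructions, such as those of \cite{Iya11} and \cite{DI20}, give only finitely many. Iyama asked whether this is always so \cite[Sec.\ 2.5]{Iya08}:
\begin{center}
\emph{For $d\geq2$, does every $d$-cluster tilting subcategory\\ of $\modd\Lambda$ have an additive generator?}
\end{center}
The question is recorded as open, and given several equivalent forms, in \cite{EN19}, \cite{DN21} and \cite{FN24}. J\o rgensen and Sen \cite{JS25} obtained $d$-abelian categories with infinitely many indecomposable objects for $d=3m+1$ by truncating derived categories of hereditary algebras. For $m\geq1$ those categories have infinitely many indecomposable projective objects, so they do not lie in a module category $\modd\Lambda$ as $d$-cluster tilting subcategories.

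In this article we answer Iyama's question for all $d\geq2$, using the following algebras.

\begin{definition}
Let $B$ be the incidence algebra over $\Q$ of the lattice of subsets of $\{1,\ldots,6d+3\}$, and let $DB$ be its dual. The $3$-fold trivial extension of $B$ is the self-injective algebra
\[
\Lambda_d=\begin{pmatrix}B&DB&0\\0&B&DB\\DB&0&B\end{pmatrix},\qquad DB\cdot DB=0 .
\]
\end{definition}

\begin{customthm}{A}\label{thmA}
Let $d\geq2$ and let $K$ be an algebraic extension of $\Q$, for instance $\Q$ or $\overline{\Q}$. Then $\modd(\Lambda_d\otimes K)$ has a $d$-cluster tilting subcategory with infinitely many isomorphism classes of indecomposable objects.
\end{customthm}

Some restriction on the field is necessary.

\begin{customthm}{A$'$}\label{thmA'}
Let $d\geq2$ and let $K$ be an uncountable field of characteristic zero. Then $\modd(\Lambda_d\otimes K)$ has no $d$-cluster tilting subcategory.
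\end{customthm}

Combining Theorem \ref{thmA} with earlier work gives the following.

\begin{customcor}{B}\label{corB}
Let $\cM\subseteq\modd\Lambda_d$ be the subcategory in Theorem \ref{thmA}.\\
i) $\cM$ is a Hom-finite $d$-abelian category with a projective generator, an injective cogenerator and infinitely many indecomposable objects.\\
ii) $\Add\cM$ is not $d$-cluster tilting in the category of all $\Lambda_d$-modules.\\
iii) The $d$-almost split sequences do not form a basis for the relations of the Grothendieck group of $\cM$.
\end{customcor}

We deduce Theorem \ref{thmA} from a result on cluster categories. The $d$-cluster category of an algebra of finite global dimension is the triangulated hull of the orbit category of its bounded derived category under $\Theta=S[-d]$, where $S$ is the Serre functor \cite{Kel05}, \cite{Ami09}. It is usually studied when the global dimension is at most $d$. We work at the opposite extreme.

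\begin{customthm}{C}\label{thmC}
Let $d\geq2$ and $m\geq 2d$. The $d$-cluster category of $(\Q A_2)^{\otimes 3m}$ has a $d$-cluster tilting subcategory without an additive generator.
\end{customthm}

The subcategory is the union of an increasing chain of $d$-rigid objects. We list the countably many objects of the cluster category and resolve them one at a time. The difficulty is that each new rigid object must be compatible with all the earlier ones. We overcome it by computing the Iyama--Yoshino reduction \cite{IY08} at every stage. The simplest case is the following.

\begin{customthm}{D}\label{thmD}
Let $B$ be a finite dimensional $\Q$-algebra of finite global dimension. Assume that the top cohomological degree of $\Theta^jB$ is at most $0$ for $j\geq2$ and tends to $-\infty$. Then $B$ is $d$-rigid in its $d$-cluster category, and the reduction at $B$ is equivalent, as an additive category, to the $d$-cluster category of $B\otimes\Q A_2$.
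\end{customthm}

Repeating this produces as many new tensor factors $\Q A_2$ as we like. Over $\Q$, their product contains every dg category with a full exceptional collection. It therefore supplies rigid objects which imitate any given object, and reducing at these resolves that object.

Several ingredients adapt known arguments. Proposition \ref{prop glue} is a dg version of Orlov's theorem on graded singularity categories \cite{Orl09}. Step 3 of Proposition \ref{prop reduction} is the silting reduction of Iyama and Yang \cite{IY18}. Lemma \ref{lem smooth} follows Iyama's proof that representation dimension is finite \cite{Iya03}; see \cite{Han26} for closely related results on truncated endomorphism algebras. The passage to a self-injective algebra follows Darp\"o and Iyama \cite{DI20}.

Section \ref{sec prelim} collects background. Section \ref{sec red} computes reductions and proves Theorem \ref{thmD}, and Section \ref{sec rigid} constructs rigid objects. Theorems \ref{thmC} and \ref{thmA} and Corollary \ref{corB} are proved in Section \ref{sec main}, and Theorem \ref{thmA'} in Section \ref{sec unc}. Section \ref{sec q} lists what remains open.

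\section{Preliminaries}\label{sec prelim}

We fix $d\geq2$. The base field is $k=\Q$, except in Section \ref{sec unc}, and $D=\Hom_k(-,k)$. We write $\Hom^i(X,Y)=\Hom(X,Y[i])$.

\subsection{Cluster tilting subcategories and reductions}

Let $\cT$ be a Hom-finite Krull--Schmidt triangulated category. For an object or subcategory $\cU$, put
\[
\cU^\perp=\{Z\in\cT\mid \Hom^i(\cU,Z)=0\text{ for }0<i<d\},
\]
and define ${}^\perp\cU$ dually. We call $\cU$ \emph{$d$-rigid} if $\cU\subseteq\cU^\perp$, and \emph{$d$-cluster tilting} if it is functorially finite and $\cU=\cU^\perp={}^\perp\cU$. For module categories one uses $\Ext^i$ in place of $\Hom^i$. If $\Lambda$ is self-injective, the $d$-cluster tilting subcategories of $\modd\Lambda$ are the preimages of those of $\smod\Lambda$.

We say that $\cU$ \emph{resolves} $Y$ if $Y$ is a direct summand of an object of $\cU[1-d]*\cdots*\cU[-1]*\cU$.

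\begin{lemma}\label{lem ct}
A $d$-rigid subcategory $\cU=\add\cU$ is $d$-cluster tilting if and only if it resolves every object.
\end{lemma}
\begin{proof}
Necessity is \cite[Thm.\ 3.1]{IY08}. Conversely, let $Y$ be a summand of $Y'\in\cU[1-d]*\cdots*\cU$. The map $Y'\to U$ to the last factor is a left $\cU$-approximation, and every map from $Y'$ to $\cU^\perp$ factors through it. So $\cU$ is covariantly finite and $\cU^\perp=\cU$. The dual argument, applied to $Y[1-d]$, gives the other half.
\end{proof}

We need only the following part of the structure of an Iyama--Yoshino reduction.

\begin{definition}\label{def red}
A \emph{reduction} from $\cT$ to $\cT'$ \emph{at} a $d$-rigid object $U\in\cT$ is a full, dense, additive functor $\phi:U^\perp\to\cT'$ such that
\begin{enumerate}
\item the kernel of $\phi$ is the ideal $[U]$ of maps factoring through $\add U$;
\item $\Hom^i(Z,Z')\cong\Hom^i(\phi Z,\phi Z')$ for $Z,Z'\in U^\perp$ and $0<i<d$.
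\end{enumerate}
\end{definition}

\begin{lemma}\label{lem rho}
Let $\phi$ be a reduction from $\cT$ to $\cT'$ at $U$.
\begin{enumerate}
\item For each $Y\in\cT$ there is $\rho Y\in\cT'$, unique up to isomorphism, with $\Hom(\rho Y,\phi Z)\cong\Hom(Y,Z)/[U]$ naturally in $Z\in U^\perp$. If $\rho Y=0$, then $\add U$ resolves $Y$.
\item If $\phi'$ is a reduction from $\cT'$ to $\cT''$ at $\phi U'$, then $\phi'\phi$ is a reduction at $U\oplus U'$. It sends $Y$ to $\rho'\rho Y$ in the sense of a).
\end{enumerate}
\end{lemma}
\begin{proof}
a) Kill $\Hom^i(U,Y)$ for $i=d-1,\ldots,1$ in turn by taking cones of right $\add U[-i]$-approximations. This gives a triangle $C\to Y\to Y'$ with $Y'\in U^\perp$ and $C\in\add U[1-d]*\cdots*\add U[-1]$. For $Z\in U^\perp$ we have $\Hom(C,Z)=0$, and each map $C[1]\to Z$ lies in $[U]$. Hence $\Hom(Y',Z)/[U]\cong\Hom(Y,Z)/[U]$, and we put $\rho Y=\phi Y'$. If $\rho Y=0$, then $Y'\in\add U$.

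b) By Definition \ref{def red} b), the object $U\oplus U'$ is $d$-rigid and $(U\oplus U')^\perp=\phi^{-1}((\phi U')^\perp)$. The rest follows from the definitions.
\end{proof}

\begin{lemma}\label{lem quot}
Let $\cP$ be a thick subcategory of a triangulated category $\cE$, and let $N,Z\in\cE$. Assume that each $Q\in\cP$ lies in a triangle $Q'\to Q\to Q''$ in $\cP$ with $\Hom(N,Q'')=0=\Hom^1(Q',Z)$. Then $\Hom_\cE(N,Z)\to\Hom_{\cE/\cP}(N,Z)$ is onto, and each map in its kernel factors through one of the objects $Q'$.
\end{lemma}
\begin{proof}
Consider a roof $N\to Z'\leftarrow Z$, where $Z\to Z'$ has cone $Q$. The map $N\to Q$ lifts to $Q'$, and $Q'\to Q$ lifts to $Z'$. After subtracting the resulting composite $N\to Q'\to Z'$, the map $N\to Z'$ lifts to $Z$. A map in the kernel factors through some $Q$, hence through $Q'$.
\end{proof}

\subsection{Dg categories}

From now on, categories are pretriangulated idempotent complete dg categories, functors are dg quasi-functors, and tensor products are derived. The morphism complex from $X$ to $Y$ is $\R(X,Y)$. For a complex or dg module $V$, we write $V\leq a$ or $V\geq a$ if its cohomology lies in these degrees. A dg algebra is \emph{connective} if it is $\leq0$. The Hochschild cochain complex is denoted by $\HH$.

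A smooth proper category $\cD$ has a Serre functor $S$. A dg module over it is perfect if and only if its values have finite dimensional total cohomology. Gluing two smooth proper categories along a functor gives a smooth proper category \cite[Thm.\ 3.24]{LS14}.

An object $T$ is \emph{silting} if it generates $\cD$ as a thick subcategory and $\R(T,T)\leq0$. It then defines a bounded t-structure with heart $\modd\End(T)$. Autoequivalences have bounded amplitude for this t-structure. So for an autoequivalence $\Theta$ and objects $X,Y$, there is $c$ with
\begin{equation}\label{eq linear}
-c|j|\leq\R(X,\Theta^jY)\leq c|j|\qquad\text{for all }j\neq0 .
\end{equation}

\subsection{Orbit categories and degenerations}

Let $\cE$ be a category with an autoequivalence $\Theta$. The orbit category has morphism complexes $\bigoplus_{j\in\mathbb Z}\R(X,\Theta^jY)$, and we call $j$ the \emph{weight}. Let $\cC(\cE)$ be its perfect derived category, with the canonical functor $\pi:\cE\to\cC(\cE)$. Objects isomorphic to some $\pi X$ are \emph{gradable}. Up to direct summands, $\cC$ commutes with quotients by $\Theta$-stable thick subcategories; see \cite{FKQ24}. We call $\cE$ \emph{locally finite} if $\bigoplus_j\Hom(X,\Theta^jY)$ is finite dimensional for all $X,Y$. Then $\cC(\cE)$ is Hom-finite and Krull--Schmidt.

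Using only the weights $j\geq0$ gives a category $\cC^+(\cE)$ and a functor $\pi^+:\cE\to\cC^+(\cE)$. A dg module over this positive orbit category is a dg $\cE$-module $M$ with a map $\Theta M\to M$. There are functors
\begin{align*}
\gr&:\cC^+(\cE)\to\cE,&\gr M&=\operatorname{cone}(\Theta M\to M),\\
\loc&:\cC^+(\cE)\to\cC(\cE),&\loc M&=\varinjlim\Theta^{-j}M,
\end{align*}
with $\gr\pi^+X=X$ and $\loc\pi^+X=\pi X$. They commute with $\Theta$-equivariant functors. We say that $Y\in\cC(\cE)$ \emph{degenerates to} $X\in\cE$ if $Y\cong\loc M$ and $X\cong\gr M$ for some $M\in\cC^+(\cE)$.

\begin{lemma}\label{lem deg}
Let $\cE$ be locally finite, let $M,M'\in\cC^+(\cE)$, and put $X=\gr M$ and $X'=\gr M'$.
\begin{enumerate}
\item If $\Hom^i(X,\Theta^jX')=0$ for all $j$, then $\Hom^i(\loc M,\loc M')=0$.
\item If $\Hom^1(X,\Theta^jX')=0$ for $j>0$, then each map $X\to X'$ lifts to a map $M\to M'$.
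\item If $\Hom^1(X,\Theta^jX)=0$ for $j>0$, then $\loc M\cong\pi X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F^j=\R(M,\Theta^jM')$. There are triangles $F^{j+1}\to F^j\to\R(X,\Theta^jX')$, and the colimit of the $F^j$ as $j\to-\infty$ is $\R(\loc M,\loc M')$. For fixed $i$ we have $H^iF^j=0$ when $j\gg0$. Indeed, this holds if $M$ and $M'$ are in the image of $\pi^+$, and it passes to cones and summands. Descending induction on $j$ gives a), and it gives $H^1F^1=0$ in b).

For c), lift the identity of $X$ to a map $\pi^+X\to M$. Its cone $C$ has $\gr C=0$, so $\loc C=0$ by a).
\end{proof}

\begin{definition}
A \emph{Serre pair} $(\cD,\Theta)$ is a nonzero smooth proper category $\cD$ which has a silting object, together with an autoequivalence $\Theta$ such that $\Theta X\cong SX[-d]$ for every object $X$.
\end{definition}

For a reduction between categories of the form $\cC(\cD)$ we make two extra requirements: $U$ is gradable, and every gradable object of the target is the image under $\phi$ of a gradable object. Lemma \ref{lem rho} b) preserves both if we choose $U'$ gradable.

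\subsection{Tensor powers of $A_2$}\label{subsec A2}

Put $\cA=D^b(\modd kA_2)$ and fix an indecomposable $kA_2$-module $L$. The indecomposable objects of $\cA$ are the $S^jL$, we have $S^3L\cong L[1]$, and $\HH(\cA)=k$. We write $\cA^n$ and $L^n$ for the tensor powers. Thus $\cA^n$ is the derived category of the Boolean lattice of rank $n$.

Two autoequivalences of $\cA^n$ which agree on objects are isomorphic. Indeed, an autoequivalence fixing the indecomposable projectives comes from an automorphism of the incidence algebra fixing the vertices. Such an automorphism is inner, because the poset has a least element.

We use two cases of the results of \cite{HIMO}, which hold over any field; see also \cite{KLM13}.
\begin{enumerate}
\item The graded singularity category of the cusp $k[y^2,y^3]$ is equivalent to $\cA$, and the grading shift $(1)$ is its Serre functor. We choose the equivalence so that the module $k[y]$ corresponds to $L$.
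\item We have $\cA^3\simeq D^b(\coh\X)$, where $\X$ is the weighted projective line of type $(3,3,3)$. Here $S=-\otimes\omega[1]$ with $\omega^3\cong\cO$. We choose the equivalence so that the exceptional object $L^3$ is a sheaf.
\end{enumerate}
Put $\cF_m=\cA^{3m}\simeq D^b(\coh\X^m)$. If $G$ is a tilting sheaf on $\X$, its external power $G^m$ is tilting in $\cF_m$. Since $\coh\X$ is hereditary,
\begin{equation}\label{eq fast}
\R(G^m,S^jG^m)\leq m-jm\qquad\text{for all }j .
\end{equation}
Twisting a tilting bundle by a very negative line bundle, we obtain a tilting bundle $G_0$ with $\Ext^1(G_0,L^3\otimes\omega^j)=0$ for all $j$. Then
\begin{equation}\label{eq G0}
\R(G_0^m,S^jL^{3m})\text{ is concentrated in degree }-jm .
\end{equation}
The Bongartz completion of $L^3$ with respect to $G_0$ is a tilting sheaf $G_1$ with $L^3\in\add G_1$.

\section{Reductions of cluster categories}\label{sec red}

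We first attach to a rigid object a graded singularity category and compute it. In Subsection \ref{subsec reduction} we show that it describes the reduction at that object.

\subsection{A graded singularity category}

Let $\Gamma=\bigoplus_{j\geq0}\Gamma_j$ be a dg algebra with a weight grading. We write $N(1)_j=N_{j+1}$ for the shift of graded dg modules. Let $\sg\Gamma$ be the idempotent completion of the quotient
\[
\operatorname{thick}\{\Gamma(j),\Gamma_0(j)\mid j\in\mathbb Z\}\,/\,\operatorname{thick}\{\Gamma(j)\mid j\in\mathbb Z\}.
\]

\begin{setup}\label{setup W}
Let $(\cD,\Theta)$ be a Serre pair and let $W\in\cD$ be \emph{admissible}. By this we mean:
\begin{enumerate}
\item $W$ is $d$-rigid;
\item $W$ has a silting direct summand $T$;
\item $E=\tau_{\leq0}\R(W,W)$ is smooth.
\end{enumerate}
Put $\Pi=\bigoplus_{j\in\mathbb Z}\R(W,\Theta^jW)$. We identify $\cD$ with the perfect graded $\Pi$-modules through $X\mapsto\bigoplus_j\R(W,\Theta^jX)$, so that $\Theta$ becomes $(1)$. Let $\Gamma\subseteq\Pi$ be the subalgebra with
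\[
\Gamma_j=0\ \ (j<0),\qquad\Gamma_j=\tau_{\leq0}\Pi_j\ \ (j=0,1),\qquad\Gamma_j=\Pi_j\ \ (j\geq2).
\]
Write $\tD=\operatorname{thick}\{\Gamma(j),E(j)\}$ and $\cP=\operatorname{thick}\{\Gamma(j)\}$, and let $q:\tD\to\sg\Gamma$ be the quotient functor. By c), the category $\tD$ contains all graded modules with finite dimensional total cohomology. For a $\Gamma$-module $N$, put $pN=N\otimes_\Gamma\Pi$ and let $N^\infty$ be the cone of $N\to pN$.
\end{setup}

\begin{lemma}\label{lem dual}
Let $N$ be a graded $\Gamma$-module.
\begin{enumerate}
\item If $N_j$ is acyclic for $j\gg0$, then $pN=0$. In particular, $p$ maps $\tD$ to $\cD$.
\item $\R(N,\Gamma(-j))\cong D(N^\infty_{j+1})[-d]$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Write $N$ as a filtered colimit of perfect modules $C$. It is enough to show that each map $pC\to pN$ is zero. Choose $n$ so large that $N_n$ and $C^\infty_n$ are acyclic. Let $\cP'$ be the thick subcategory generated by the summand of $\Gamma(-n)$ which belongs to $T$. Since $T$ is silting, $p:\cP'\to\cD$ is an equivalence, so $pC\cong pQ$ for some $Q\in\cP'$. By the choice of $n$, this isomorphism lifts to a map $Q\to C$, and $\R(Q,N)=0$. The claim follows.

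b) An isomorphism $\Theta W\cong SW[-d]$ gives a functional on $H^d\Pi_1$. By Serre duality it induces an isomorphism of right $\Pi$-modules $\Pi\cong D\Pi(-1)[-d]$. Since $W$ is $d$-rigid, $\Pi_0$ and $\Pi_1$ have no cohomology in degrees $1,\ldots,d-1$. Checking weight by weight, we get a triangle
\[
\Gamma\longrightarrow D\Pi(-1)[-d]\longrightarrow D\Gamma(-1)[-d].
\]
Shift it by $(-j)$ and apply $\R(N,-)$.
\end{proof}

Let $\cD[W]$ be the gluing of $\cD$ and $\per E$ along $\R(W,-)$. Its objects are pairs $(X,V)$ with $X\in\cD$ and $V\in\per E$, equipped with a map $V\to\R(W,X)$. Writing a cone as a quotient, we have
\begin{equation}\label{eq hom}
\R((X,V),(X',V'))=\fib\big(\R(X,X')\to\R_E(V,\R(W,X')/V')\big).
\end{equation}
The category $\cD[W]$ is smooth and proper. For $\ell\gg0$ it has the silting object $(T,\R(W,T))\oplus(0,E)[\ell]$.

\begin{proposition}\label{prop glue}
There is an equivalence $\sg\Gamma\simeq\cD[W]$.
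\end{proposition}
\begin{proof}
Let $\cG\subseteq\tD$ consist of the modules $N$ such that $N_j$ is acyclic for $j<0$ and $N^\infty_j$ is acyclic for $j>0$. It contains each $V\in\per E$, placed in weight $0$. For $X\in\cD$ it contains $X^+=\bigoplus_{j\geq0}\R(W,\Theta^jX)$, and $pX^+=X$. It is enough to check this for $X=W$, where $W^+/\Gamma$ is finite dimensional.

There are no maps from a module in weights $\geq0$ to a module in weights $<0$. So for $N\in\cG$ we have
\[
\R(N,X^+)=\R(pN,X),\qquad\R(N,V)=\R_E(N_0,V).
\]
Each $N\in\cG$ is the fibre of $(pN)^+\to\R(W,pN)/N_0$. Comparing with \eqref{eq hom}, we see that $N\mapsto(pN,N_0)$ is an equivalence $\cG\to\cD[W]$.

Each $Q\in\cP$ lies in a triangle $Q'\to Q\to Q''$, with $Q'$ generated in weights $<0$ and $Q''$ generated in weights $\geq0$. We have $\R(Q',\cG)=0$, and $\R(\cG,Q'')=0$ by Lemma \ref{lem dual} b). By Lemma \ref{lem quot}, $q$ is fully faithful on $\cG$.

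It remains to show that the thick subcategory $\cH$ generated by $\cG$ and $\cP$ is $\tD$. The module $W^+/\Gamma\in\cH$ lives in weights $0$ and $1$, and its weight $1$ part is $DE[-d]$. Since $DE$ generates $\per E$, we get $E(-1)\in\cH$. Since $\Gamma_{\geq1}(1)\in\cG$, we also get $E(1)\in\cH$. Hence $\cG(\pm1)\subseteq\cH$. So $\cH$ is stable under $(\pm1)$ and contains every $E(j)$.
\end{proof}

We write $\Theta_W$ for the autoequivalence of $\cD[W]$ given by $(1)$. For $X\in\cD$ put
\[
X_W=(X,\tau_{\leq d-1}\R(W,X))\in\cD[W].
\]
This construction preserves direct sums.

\begin{lemma}\label{lem HH}
\begin{enumerate}
\item $\tau_{\leq0}\R(X_W,X_W)\simeq\tau_{\leq0}\R(X,X)$ as dg algebras.
\item There is a triangle $\HH(\cD[W])\to\HH(\cD)\to\HH(E,\R(W,W)/E)$, whose last term is $\geq d$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) For $X_W$, the last complex in \eqref{eq hom} is $\geq1$.

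b) The Hochschild complex of a gluing along a functor $\Phi$ is the fibre of the map from the sum of the two Hochschild complexes to $\R(\Phi,\Phi)$; see \cite[Thm.\ 7.7]{Kuz09}. Here $\R(\Phi,\Phi)=\HH(E,\R(W,W))$, which gives the triangle. The bound holds because $E$ is connective and $\R(W,W)/E\geq d$.
\end{proof}

\subsection{Tensor products}

\begin{setup}
We keep Set-up \ref{setup W}. Let $\cF$ be a smooth proper category with an autoequivalence $\Sigma$ and a generator $G$. For any weight graded dg algebra $\Delta$, put $\Delta\circ G=\bigoplus_j\Delta_j\otimes\R(G,\Sigma^jG)$.
\end{setup}

The objects $\Delta(j)\otimes\Sigma^jG$ compactly generate the tensor product of the derived categories of graded $\Delta$-modules and of $\cF$. Their morphism complexes form $\Delta\circ G$. Hence
\begin{equation}\label{eq segre}
\sg(\Delta\circ G)\simeq(\sg\Delta)\otimes\cF .
\end{equation}
Here $(1)$ corresponds to $(1)\otimes\Sigma$, and $\bigoplus_jN_j\otimes\R(G,\Sigma^jF)$ corresponds to $N\otimes F$.

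\begin{lemma}\label{lem tensor}
\begin{enumerate}
\item If $W=T$ is silting, then $(\cD[T],\Theta_T)\simeq(\cD\otimes\cA,\Theta\otimes S)$. If $\R(T,X)\leq d-1$, then $X_T$ corresponds to $X\otimes L$.
\item Let $G\in\cF$ be tilting, and assume that $(\cD\otimes\cF,\Theta\otimes S)$ is a Serre pair. Then $W\otimes G$ is admissible, and
\[
((\cD\otimes\cF)[W\otimes G],(\Theta\otimes S)_{W\otimes G})\simeq(\cD[W]\otimes\cF,\Theta_W\otimes S).
\]
If $\R(G,F)$ is concentrated in degree $0$, then $(X\otimes F)_{W\otimes G}$ corresponds to $X_W\otimes F$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) We have $\Pi_0\leq0$ and $\Pi_1\geq d$, so $\Gamma\simeq k[y^2,y^3]\circ T$. Apply \eqref{eq segre} with $(\cF,\Sigma)=(\cD,\Theta)$. The object $X_T$ is represented by $X^+$, which corresponds to $k[y]\otimes X$.

b) The complexes $\R(G,G)$ and $\R(G,SG)$ are concentrated in degree $0$. So $W\otimes G$ is admissible, and the algebra attached to it is $\Gamma\circ G$. Apply \eqref{eq segre} with $\Sigma=S$.
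\end{proof}

\subsection{The reduction}\label{subsec reduction}

\begin{setup}
We keep Set-up \ref{setup W} and assume that $W$ is \emph{steep}. This means that $\R(W,\Theta^jW)\leq0$ for $j\geq2$, and that its top degree tends to $-\infty$ as $j\to\infty$. We call $X\in\cD$ \emph{separated} for $W$ if
\[
\R(W,\Theta^jX)\leq d-1\ \text{ for }j>0,\qquad\R(W,\Theta^jX)\geq d\ \text{ for }j<0 .
\]
\end{setup}

By Serre duality, $\cD$ is then locally finite, $\Gamma\leq0$ and $\Pi/\Gamma\geq d$. In particular, $U=\pi W$ is $d$-rigid in $\cC(\cD)=\per\Pi$.

\begin{proposition}\label{prop reduction}
The pair $(\cD[W],\Theta_W)$ is a locally finite Serre pair, and there is a reduction from $\cC(\cD)$ to $\cC(\cD[W])$ at $\pi W$. If $Y$ degenerates to an object $X$ which is separated for $W$, then $\rho Y$ degenerates to $X_W$.
\end{proposition}
\begin{proof}
\emph{Step 1: ungraded modules.} We first check that $\tD$ is locally finite. For maps from $\Gamma$ this is clear, and for maps from $E$ to $\Gamma$ it follows from Lemma \ref{lem dual} b). For maps from $E$ to $E$, use the bar resolution. The weight $w>0$ part of $E\otimes_\Gamma E$ is built from the complexes $\Gamma_{w_1}\otimes_E\cdots\otimes_E\Gamma_{w_r}[r]$ with $w_i>0$ and $\sum w_i=w$. These have finite dimensional cohomology, and their top degree tends to $-\infty$ as $w\to\infty$.

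Each $N'\in\tD$ has finitely many weights in each cohomological degree, so it is the product of its weight components. Hence the complex of ungraded maps from $N\in\tD$ to $N'$ is $\prod_j\R(N,N'(j))\simeq\bigoplus_j\R(N,N'(j))$. So $\tC=\cC(\tD)$ is the thick subcategory of ungraded $\Gamma$-modules generated by $\Gamma$ and $E$.

The functors $p$ and $q$ induce functors from $\tC$ to $\cC(\cD)$ and $\cC(\cD[W])$. The second identifies $\cC(\cD[W])$ with the idempotent completion of $\tC/\per\Gamma$. For $N\in\tC$, the module $N^\infty$ is bounded below. The proof of Lemma \ref{lem dual} b) gives $\R(N,\Gamma)\cong D(N^\infty)[-d]$, so
\begin{equation}\label{eq cm}
N^\infty\geq d\iff\Hom^i(N,\Gamma)=0\text{ for all }i>0 .
\end{equation}

\emph{Step 2: the functor $p$.} The ideal $H^0\Gamma_{>0}$ is nilpotent and $E$ is smooth. So every $\Gamma$-module with finite dimensional total cohomology lies in the thick subcategory generated by $E$. Such modules lie in $\tC$ and are killed by $p$.

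It follows that $\tau_{\leq a}Y\in\tC$ for all $Y\in\per\Pi$ and all $a$: this holds for $Y=\Pi$ and passes to cones and summands. The modules $\tau_{>a}Y$ and $\Pi/\Gamma$ are colimits of finite dimensional ones. Hence $p\tau_{\leq a}Y\cong Y$.

Put $\cZ=\{Z\in\tC\mid Z\leq0,\ Z^\infty\geq d\}$. For $N\in\tC$ and $Z\in\cZ$, the map $\R(N,Z)\to\R(pN,pZ)$ has cone $\R(N,Z^\infty)$. Therefore
\begin{equation}\label{eq p}
\Hom^i(N,Z)\cong\Hom^i(pN,pZ)\qquad\text{if }N\leq a\text{ and }i<d-a .
\end{equation}
So $p:\cZ\to U^\perp$ is an equivalence with inverse $\tau_{\leq0}$, and it preserves $\Hom^i$ for $0<i<d$.

\emph{Step 3: the functor $q$.} Since $\Gamma$ is connective, each perfect module lies in a triangle $Q'\to Q\to Q''$. Here $Q'$ is built from $\add\Gamma[i]$ with $i\leq0$, and $Q''$ from $\add\Gamma[i]$ with $i>0$. If $Z\leq0$, each map $Q'\to Z$ factors through $\add\Gamma$. So for $N^\infty\geq d$ and $Z\leq0$, Lemma \ref{lem quot} and \eqref{eq cm} give
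\begin{equation}\label{eq q}
\begin{aligned}
\Hom(qN,qZ)&=\Hom(N,Z)/[\Gamma],\\
\Hom^i(qN,qZ)&=\Hom^i(N,Z)\quad\text{for }i>0.
\end{aligned}
\end{equation}

Each $N\in\tC$ is isomorphic in $\tC/\per\Gamma$ to an object of $\cZ$. First kill the top cohomology of $N$ by cones of maps from shifts of free modules, until $N\leq0$. Next let $i>0$ be maximal with $\Hom^i(N,\Gamma)\neq0$, and replace $N$ by the fibre of a left $\add\Gamma[i]$-approximation. This keeps $N\leq0$ and lowers $i$, so the process ends in $\cZ$. If $N$ is graded, all the maps can be chosen homogeneous, and the result is graded.

Thus $\tC/\per\Gamma\simeq\cZ/[\Gamma]\simeq U^\perp/[U]$. This category is Hom-finite and Krull--Schmidt, so it equals $\cC(\cD[W])$, and $\cD[W]$ is locally finite. The functor $\phi=q\tau_{\leq0}$ is the required reduction. Equations \eqref{eq p} and \eqref{eq q} with $N=\tau_{\leq d-1}Y$ show that
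\begin{equation}\label{eq rho}
\rho Y\cong q\,\tau_{\leq d-1}Y .
\end{equation}

\emph{Step 4: the Serre functor.} Let $Z,Z'\in\tD$ have their underlying modules in $\cZ$. Taking weight $0$ parts in \eqref{eq p} and \eqref{eq q} gives isomorphisms, natural in $Z'$,
\begin{align*}
D\Hom^1(qZ,qZ')&\cong D\Hom^1(pZ,pZ')\\
&\cong\Hom^{d-1}(pZ',\Theta pZ)\cong\Hom^{d-1}(qZ',\Theta_WqZ).
\end{align*}
On these objects $q$ is full and dense onto $\cD[W]$. Hence $SqZ\cong\Theta_WqZ[d]$, and $(\cD[W],\Theta_W)$ is a Serre pair.

\emph{Step 5: degenerations.} Let $Y=\loc M$ and $X=\gr M$. For $X_1,X_2\in\cD$ and $j\geq0$, the functor $p$ induces $\R(X_1^+,X_2^+(j))\simeq\R(X_1,\Theta^jX_2)$. So $M$ lifts to an object $\widetilde M\in\cC^+(\tD)$ with $p\widetilde M\cong M$ and $\gr\widetilde M\cong X^+$.

Place $V=\tau_{\geq d}\R(W,X)$ in weight $0$. Then $\R(X^+,V(j))=0$ for $j>0$. By Lemma \ref{lem deg} b), the canonical map $X^+\to V$ lifts to $\widetilde M\to\pi^+V$. Let $M'$ be the fibre of the lift. Then $pM'\cong M$, and $N=\gr M'$ is the object of $\cG$ corresponding to $X_W$.

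Since $X$ is separated, $N\leq d-1$ and $N^\infty\geq d$. These two conditions are the vanishing of $\Hom^i(\Gamma,N(j))$ for $i\geq d$ and of $\Hom^i(N,\Gamma(j))$ for $i>0$, for all $j$. By Lemma \ref{lem deg} a) and \eqref{eq cm}, they also hold for $\loc M'$. As $p\loc M'\cong Y$, we get $\loc M'\cong\tau_{\leq d-1}Y$. By \eqref{eq rho}, $\rho Y\cong\loc qM'$, and $\gr qM'\cong X_W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The hypothesis says that the silting object $B$ is steep. Apply Proposition \ref{prop reduction} and Lemma \ref{lem tensor} a).
\end{proof}

\section{A supply of rigid objects}\label{sec rigid}

\subsection{Embeddings into tensor powers of $A_2$}

\begin{setup}
For a finite poset $Q$, let $D(Q)$ be the bounded derived category of functors $Q\to\modd k$. The projective $P_x$ is supported on $\{x'\geq x\}$.
\end{setup}

The next lemma is where we need $k$ to be $\Q$, and not merely countable.

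\begin{lemma}\label{lem embed}
Let $\cE$ be a proper category with a full exceptional collection, and let $F\in\cE$. There are an integer $n$ and a fully faithful functor $\iota:\cE\to\cA^n$ with $\R(\iota(-),L^n)\simeq\R(-,F)$.
\end{lemma}
\begin{proof}
Let $Q$ be a finite poset and $Z\in D(Q)$. We claim that there are a finite simplicial complex $\Sigma$ and subcomplexes $\Sigma_x$, increasing with $x\in Q$, whose reduced chains $\widetilde C(\Sigma_\bullet;\Q)$ are isomorphic in $D(Q)$ to a shift of $Z$.

The object $Z$ is an iterated cone of shifted projectives, so we may argue by induction. A map $P_x[i]\to\widetilde C(\Sigma_\bullet)$ is a class in $\widetilde H_i(\Sigma_x;\Q)$. By Serre's theorem, rational stable homotopy equals rational homology \cite{Ser53}. So after suspending $\Sigma$ enough times, a nonzero multiple of this class is represented by a simplicial map from a sphere. Attach a cell along this map, and include it in $\Sigma_{x'}$ exactly when $x'\geq x$. The new diagram realises the cone, which proves the claim.

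Let $P$ be the face poset of $\Sigma$, and put $\widehat Q=\{*\}\sqcup P\sqcup Q$. Here $*$ is the least element, and $\sigma<x$ if and only if $\sigma\in\Sigma_x$. Extension by zero embeds $D(Q)$ in $D(\widehat Q)$. The simple module $I$ at $*$ is injective and exceptional, and $\R(D(Q),I)=0$.

Let $M\in D(Q)$. Since $\R(P_*,M)=0$, we have $\R(I,M)=\R(k_{P\sqcup Q},M)[-1]$, where $k_{P\sqcup Q}$ is the constant module on $P\sqcup Q$. The left Kan extension $C$ of $k_P$ satisfies $\R(C,M)=0$, and its value at $x\in Q$ is the chain complex of $\Sigma_x$. So the cone of $C\to k_{P\sqcup Q}$ is $\widetilde C(\Sigma_\bullet)[1]$. It follows that a shift $I'$ of $I$ satisfies
\[
\R(I',-)\simeq\R(Z,-)\quad\text{on }D(Q).
\]

A category with a full exceptional collection is obtained by repeatedly gluing on an exceptional object in this way. By induction, $\cE$ embeds in some $D(Q)$. Apply the construction once more, with $Z=S^{-1}F$ computed in $\cE$. Then embed $\widehat Q$ as a full subposet of a Boolean lattice.

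Right Kan extension is a fully faithful functor $D(\widehat Q)\to\cA^n$. It sends $I'$ to a shift $J$ of an indecomposable injective. For $M\in\cE$ we get $\R(M,SJ)\simeq D\R(J,M)\simeq\R(M,F)$. Finally, $SJ$ is a tensor product of indecomposable objects of $\cA$, so an autoequivalence of $\cA^n$ takes it to $L^n$.
\end{proof}

\begin{proposition}\label{prop cover}
Let $\cD$ be a smooth proper category with a silting object, and let $E$ be a smooth proper connective dg algebra. Let $\psi:\cD\to\per E$ be a functor, $Z\in\cD$, and $h$ an integer. There are an integer $n$, an object $W\in\cD\otimes\cA^n$, and maps
\[
\HH(\cD)\otimes E\to\R(W,W),\qquad\psi(X)\to\R(W,X\otimes L^n)
\]
with the following properties.
\begin{enumerate}
\item The first is a map of dg algebras which extends the natural action of $\HH(\cD)$. The second is $E$-linear and natural in $X\in\cD$.
\item The first map, and the second for $X=Z$, are isomorphisms on cohomology in degrees $\leq h$.
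\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cE\simeq\cD^{\mathrm{op}}\otimes\per E$ be the category of functors $\cD\to\per E$. Let $W_0\in\cD\otimes\cE$ corepresent evaluation, so that $\R(W_0,X\otimes\psi)=\psi(X)$. Then $W_0$ is the tensor product of $E$ with the kernel of $S^{-1}$, and $\R(W_0,W_0)\simeq\HH(\cD)\otimes E$.

We have $\cE=\per C$ for a proper connective dg algebra $C$. Let $C_s$ be the dg category with objects $0,\ldots,s$ whose morphism complex from $i$ to $j$ is $C$ for $i<j$, is $k$ for $i=j$, and is zero otherwise. Then $\per C_s$ has a full exceptional collection. Restriction along $C_s\to C$ gives a functor $r:\cE\to\per C_s$.

Let $\Omega$ be the cone of the multiplication $C\otimes C\to C$, so that $\Omega\leq-1$. The reduced bar complex computing $C\otimes_{C_s}C$ has one term $C^{\otimes(|I|+1)}$ for each nonempty subset $I\subseteq\{0,\ldots,s\}$. It shows that the cone of $C\otimes_{C_s}C\to C$ is $\Omega^{\otimes_C(s+1)}$. So for $M,M'\in\cE$ there is a triangle
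\[
\R(M\otimes_C\Omega^{\otimes_C(s+1)},M')\to\R(M,M')\to\R(rM,rM').
\]
Its first term is $\geq s-c$, where $c$ depends only on $M$ and $M'$. By d\'evissage, the same estimate holds for $1\otimes r$ on any two objects of $\cD\otimes\cE$.

Choose $s$ large. Apply Lemma \ref{lem embed} to $\per C_s$ with $F=r\psi$, and put $W=(1\otimes\iota r)W_0$. Then $\R(W,X\otimes L^n)\simeq\R((1\otimes r)W_0,X\otimes r\psi)$. Both maps are induced by $1\otimes r$.
\end{proof}

\subsection{Smooth endomorphism algebras}

\begin{setup}
Let $\cD$ be a smooth proper category with a silting object. We write $H^t$ for cohomology with respect to the associated t-structure.
\end{setup}

\begin{lemma}\label{lem smooth}
Each $X\in\cD$ is a direct summand of an object $Z$ such that $\tau_{\leq0}\R(Z,Z)$ is smooth.
\end{lemma}
\begin{proof}
Put $X_0=X$. Given $X_i\neq0$, let $t$ be its top degree, let $H=H^tX_i$, and let $J$ be the radical of $\End(X_i)$. Let $X_{i+1}$ be the fibre of $X_i\to(H/JH)[-t]$. The total length of the cohomology drops, so eventually $X_i=0$. Put $Z_i=\bigoplus_{j\geq i}X_j$ and $E_i=\tau_{\leq0}\R(Z_i,Z_i)$. We prove that $E_i$ is smooth by descending induction.

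Let $V$ be an indecomposable summand of $X_i$ which is not in $\add Z_{i+1}$. The map $X_{i+1}\to X_i$ has a direct summand $V'\to V$. Its cone $C$ is a summand of $(H/JH)[-t]$. Since $\R(Z_i,C)\geq0$, the map $\Hom^n(Z_i,V')\to\Hom^n(Z_i,V)$ is bijective for $n<0$ and injective for $n=0$. For $n=0$, its image consists of the maps $f$ such that $H^tf$ lands in $JH$.

We claim that this image is the radical. It lies in the radical because $V$ is not a summand of $V'$. It contains the radical maps $X_i\to V$ by definition. Now let $j>i$. Radical endomorphisms of $X_{j-1}$ lift to maps $X_{j-1}\to X_j$. So, inductively, $H^tX_j$ is the sum of the images of maps $X_i\to X_j$. Each composite $X_i\to X_j\to V$ is radical, and hence the image contains all maps $X_j\to V$.

The simple $E_i$-module at $V$ is therefore the cone of the map between the projectives at $V'$ and $V$. These simple modules are perfect and mutually orthogonal, their derived endomorphism algebras are division algebras, and they receive no maps from $\per E_{i+1}$. Together with $\per E_{i+1}$ they generate $\per E_i$. Division algebras over $\Q$ are separable, so $\per E_i$ is a gluing of smooth proper categories. Take $Z=Z_0$.
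\end{proof}

\section{Construction of the cluster tilting subcategories}\label{sec main}

\subsection{Following one object through reductions}

\begin{setup}
Let $(\cD,\Theta)$ be a Serre pair.
\begin{enumerate}
\item It is \emph{$h$-connected} if $\HH^0(\cD)=k$ and $\HH^i(\cD)=0$ for $0\neq i<h$.
\item It is \emph{ample} if $(\cD,\Theta)=(\cB\otimes\cF_m,\Theta_\cB\otimes S)$, where $\cB$ is smooth and proper and has a silting object $T_\cB$ with $\R(T_\cB,\Theta_\cB T_\cB)\leq c$ and $m\geq2c\geq2$.
\item An object $X\in\cD$ is a \emph{clean degeneration} of $Y\in\cC(\cD)$ if $Y$ degenerates to $X$ and there is a steep silting object $T$ such that $X$ is separated for $T$ and $\R(T,X)\leq d-1$.
\end{enumerate}
\end{setup}

In an ample pair, $\R(T_\cB,\Theta_\cB^jT_\cB)\leq cj$ for $j\geq0$. By \eqref{eq fast}, the silting object $T_\cB\otimes G^m$ is steep for each tilting sheaf $G$. By Lemma \ref{lem HH} b) and the K\"unneth formula, $d$-connectedness passes from $\cD$ to $\cD[W]$ and to $\cD\otimes\cA$.

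\begin{lemma}\label{lem clean}
If $(\cD,\Theta)$ is ample, every $Y\in\cC(\cD)$ has a clean degeneration.
\end{lemma}
\begin{proof}
Regard dg $\cD$-modules as dg modules over the sheaf $\R(T_\cB,T_\cB)\otimes\cO_{\X^m}$, with the standard t-structure. By smoothness, $\cD$ consists of those with bounded coherent cohomology. The functor $\Theta$ sends modules $\leq0$ to modules $\leq-1$, so $\Theta^{-1}$ sends modules $\geq0$ to modules $\geq1$.

An object $Y\in\cC(\cD)$ is a module with an isomorphism $\Theta Y\to Y$, and its cohomology sheaves are coherent. Each truncation $\tau_{\leq a}Y$ inherits a map $\Theta\tau_{\leq a}Y\to\tau_{\leq a}Y$. We claim that $\tau_{\leq a}Y\in\cC^+(\cD)$.

A module $N$ with a map $\Theta N\to N$ and bounded coherent cohomology lies in $\cC^+(\cD)$, because it is the cone of a map $\pi^+\Theta N\to\pi^+N$. For $Y=\pi X$, the module $\tau_{\leq a}Y$ differs from $\pi^+X$ by such modules. Truncation is exact up to such modules, so the claim passes to cones and summands.

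Put $M=\tau_{\leq d-1}Y$ and $X=\gr M$. Then $\loc M\cong Y$ and $X\leq d-1$. The triangle $X\to\Theta\tau_{\geq d}Y\to\tau_{\geq d}Y$ shows that $\Theta^{-1}X\geq d$. Hence $\Theta^jX\leq d-1-j$ for $j\geq0$, and $\Theta^jX\geq d$ for $j<0$.

Let $T=T_\cB\otimes G^m$ with $G$ a tilting bundle. The functor $\R(T,-)$ preserves lower bounds and raises upper bounds by at most $m$. So the required inequalities hold for $j<0$ and for $j\geq m$. For $0\leq j<m$ they hold by Serre vanishing, once $G$ is twisted by a sufficiently negative line bundle.
\end{proof}

\begin{lemma}\label{lem room}
Let $X$ be a clean degeneration of $Y\in\cC(\cD)$. For each $n$, the pair $(\cD\otimes\cA^n,\Theta\otimes S)$ is a Serre pair, and there is a reduction from $\cC(\cD)$ to $\cC(\cD\otimes\cA^n)$ such that $X\otimes L^n$ is a clean degeneration of $\rho Y$.
\end{lemma}
\begin{proof}
We may assume $n=1$. Let $T$ be as in the definition of a clean degeneration. Proposition \ref{prop reduction} and Lemma \ref{lem tensor} a) give a reduction for which $\rho Y$ degenerates to $X\otimes L$. In $\cA$, the functor $S^j$ sends modules to complexes $\leq0$ if $j\geq0$, and to complexes $\geq0$ if $j\leq0$. So $T\otimes kA_2$ is steep and shows that this degeneration is clean.
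\end{proof}

In the next lemma $W$ need not be steep.

\begin{lemma}\label{lem move}
Let $X$ be a clean degeneration of $Y\in\cC(\cD)$, and let $W\in\cD$ be admissible. For $m\gg0$, the pair $(\cD[W]\otimes\cF_m,\Theta_W\otimes S)$ is an ample Serre pair, and the following hold.
\begin{enumerate}
\item There is a reduction from $\cC(\cD)$ to $\cC(\cD[W]\otimes\cF_m)$ such that $X_W\otimes L^{3m}$ is a clean degeneration of $\rho Y$.
\item If $X\in\add W$, there is a reduction between the same categories with $\rho Y=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a silting object $T'$ of $\cD[W]$ with $\R(T',X_W)\leq d-1$. Choose $c\geq1$ so that \eqref{eq linear} holds for $(W,W)$, $(W,X)$, $(T',T')$ and $(T',X_W)$. Let $m\geq2c+d$. By Lemma \ref{lem room}, we may first reduce to $\cD\otimes\cF_m$, where the image $Y'$ of $Y$ degenerates to $X\otimes L^{3m}$.

By \eqref{eq fast}, the admissible objects $W\otimes G_0^m$ and $W\otimes G_1^m$ are steep. By Proposition \ref{prop reduction} and Lemma \ref{lem tensor} b), each gives a reduction to the Serre pair $\cD[W]\otimes\cF_m$. This pair is ample by the choice of $m$.

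a) Reduce at $W\otimes G_0^m$. By \eqref{eq G0}, the object $X\otimes L^{3m}$ is separated for it. So the image of $Y'$ degenerates to $X_W\otimes L^{3m}$. By \eqref{eq G0} again, $T'\otimes G_0^m$ shows that this degeneration is clean.

b) Reduce at $W\otimes G_1^m$. Its image $U$ in the cluster category is $d$-rigid, and $X\otimes L^{3m}\in\add(W\otimes G_1^m)$. Lemma \ref{lem deg} c) gives $Y'\cong\pi(X\otimes L^{3m})\in\add U$. So $Y'$ is sent to zero.
\end{proof}

\subsection{Resolving one object}

\begin{setup}
Let $(\cD,\Theta)$ be an ample $d$-connected Serre pair, and let $Y\in\cC(\cD)$.
\end{setup}

\begin{proposition}\label{prop kill}
There is a reduction from $\cC(\cD)$ to $\cC(\cD')$ with $\rho Y=0$, where $\cD'$ is again an ample $d$-connected Serre pair.
\end{proposition}
\begin{proof}
We use the following observation three times. Let $W'$ be a $d$-rigid object of a Serre pair, with $\tau_{\leq0}\R(W',W')$ smooth, and let $T$ be silting. Then $W'\oplus T[\ell]$ is admissible for $\ell\gg0$. Indeed, $\R(W',T[\ell])\leq0$, while $\R(T[\ell],W')$ lies in arbitrarily high degrees. So the truncated endomorphism algebra is triangular, with smooth corners.

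Say that $Z\in\cD$ \emph{carries} $Y$ if some direct summand of $Z$ is a clean degeneration of $Y$. By Lemmas \ref{lem clean} and \ref{lem smooth}, there is an object $Z$ carrying $Y$ such that $E=\tau_{\leq0}\R(Z,Z)$ is smooth. Choose $a\geq0$ with $E\geq-a$, and put $h=a+d$.

Lemmas \ref{lem room} and \ref{lem move} a) allow us to replace $(\cD,Z)$ by $(\cD\otimes\cA^n,Z\otimes L^n)$ or by $(\cD[W]\otimes\cF_m,Z_W\otimes L^{3m})$. The new object carries the image of $Y$, and the new pair is $d$-connected. By Lemma \ref{lem HH} a), the algebra $E$ does not change.

\emph{Step 1: we make $\cD$ $h$-connected.} Apply Proposition \ref{prop cover} with the algebra $k$ and $\psi=0$. It gives $W'\in\cD\otimes\cA^n$ such that $\HH(\cD)\to\R(W',W')$ is an isomorphism in degrees $\leq h$. Since $\cD$ is $d$-connected, $W'$ is $d$-rigid and $\tau_{\leq0}\R(W',W')=k$. Put $W=W'\oplus T[\ell]$, with $T$ silting in $\cD\otimes\cA^n$ and $\ell\gg0$. Write $E_W=\tau_{\leq0}\R(W,W)$.

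The $E_W$-bimodule $J=\R(W,W)/E_W$ has the sub-bimodule $J'=\tau_{>0}\R(W',W')$, and $J/J'$ lies in arbitrarily high degrees. As $E_W$ is triangular with corner $k$ at $W'$, we have $\HH(E_W,J')=J'$. So restriction to this corner, $\HH(E_W,J)\to J'$, is an isomorphism in degrees $\leq h$. Hence $\HH(\cD)\to\HH(E_W,J)$ is an isomorphism in degrees $1,\ldots,h$.

By Lemma \ref{lem HH} b), the category $(\cD\otimes\cA^n)[W]$ is $h$-connected, and so is its tensor product with $\cF_m$. After making the two replacements, we may assume that $\cD$ is $h$-connected.

\emph{Step 2: we make $Z$ $d$-rigid.} Apply Proposition \ref{prop cover} with the algebra $E$ and $\psi=\R(Z,-)$. It gives $W'\in\cD\otimes\cA^n$. Since $\cD$ is $h$-connected and $E\geq-a$, the cone of $E\to\HH(\cD)\otimes E$ is $\geq d$. So $W'$ is $d$-rigid and $\tau_{\leq0}\R(W',W')\simeq E$.

Put $\widehat Z=Z\otimes L^n$, and let $u:W'\to\widehat Z$ correspond to the identity in $\psi(Z)$. By naturality, composition with $u$ is a map
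\begin{equation}\label{eq u}
\R(\widehat Z,\widehat Z)\longrightarrow\R(W',\widehat Z)
\end{equation}
which is an isomorphism in degrees $\leq d$. By $E$-linearity, $u$ freely generates the $E$-module $\tau_{\leq0}\R(W',\widehat Z)$.

Put $W=W'[d-1]\oplus T[\ell]$, with $\ell$ so large that also $\R(T[\ell],\widehat Z)\geq d$. Then $\tau_{\leq d-1}\R(W,\widehat Z)$ is the projective module at the summand $W'[d-1]$, shifted by $[1-d]$ and generated by $u$. So \eqref{eq hom} becomes
\[
\R(\widehat Z_W,\widehat Z_W)=\fib\big(\R(\widehat Z,\widehat Z)\longrightarrow\tau_{>0}\R(W',\widehat Z)\big),
\]
where the map is induced by \eqref{eq u}. This fibre has no cohomology in degrees $1,\ldots,d$. After making the two replacements, we may assume that $Z$ is $d$-rigid.

\emph{Step 3: we reduce at $Z$.} Now $W=Z\oplus T[\ell]$ is admissible for $\ell\gg0$, and $\add W$ contains a clean degeneration of $Y$. Apply Lemma \ref{lem move} b), and compose all the reductions using Lemma \ref{lem rho} b).
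\end{proof}

\subsection{Proofs of the main results}

\begin{setup}
Let $m\geq2d$, and put $\cD=\cF_m$ and $\Theta=S[-d]$.
\end{setup}

The following is Theorem \ref{thmC}, with an additional statement about gradings.

\begin{theorem}\label{thm cluster}
There are objects $X_1,X_2,\ldots$ of $\cD$ such that $\cU=\add\{\pi X_i\mid i\geq1\}$ is $d$-cluster tilting in $\cC(\cD)$ and has no additive generator.
\end{theorem}
\begin{proof}
The pair $(\cD,\Theta)$ is $d$-connected, since $\HH(\cD)=k$. It is ample, with $\cB=\per k$, $\Theta_\cB=[-d]$ and $c=d$. The category $\cC(\cD)$ is Hom-finite over a countable field and is generated by one object. So it has countably many isomorphism classes $Y_1,Y_2,\ldots$.

We construct gradable objects $U_i=\pi X_i$, each a direct summand of the next, and reductions at $U_i$ from $\cC(\cD)$ to $\cC(\cD_i)$. The $\cD_i$ will be ample $d$-connected Serre pairs. Start with $U_0=0$ and $\cD_0=\cD$. Given the reduction at $U_{i-1}$, apply Proposition \ref{prop kill} to the image of $Y_i$ in $\cC(\cD_{i-1})$ and compose. The new reduction sends $Y_i$ to zero, so $\add U_i$ resolves $Y_i$ by Lemma \ref{lem rho}.

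Thus $\cU$ is $d$-rigid and resolves every object. By Lemma \ref{lem ct} it is $d$-cluster tilting. If it had an additive generator, then $\cU=\add U_i$ for some $i$. This would give $U_i^\perp=\add U_i$ and $\cC(\cD_i)=0$, which is false because $\cD_i\neq0$.
\end{proof}

Now take $m=2d+1$. Then $\cD=\cA^{6d+3}=D^b(\modd B)$, and $S^3\cong[6d+3]$. Hence $\Theta^6\cong[6d+6]$. Let $\cT$ be the perfect derived category of the orbit category of $\cD$ under $\Theta^6$.

\begin{lemma}\label{lem stable}
We have $\smod\Lambda_d\simeq\cT$. The same holds after any extension of the base field.
\end{lemma}
\begin{proof}
Let $\widehat B$ be the repetitive category of $B$, with Nakayama automorphism $\nu$, so that $\Lambda_d=\widehat B/\nu^3$. The simple $\Lambda_d$-modules lift to $\widehat B$. Therefore $D^b(\modd\Lambda_d)$ is the perfect derived category of the orbit category of $D^b(\modd\widehat B)$ under $\nu^3$. Dividing by the perfect complexes gives the same relation between the stable categories, which are idempotent complete.

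Happel's theorem \cite{Hap88} identifies $\smod\widehat B$ with $\cD$, and $\nu$ acts on objects as $S[1]$. So $\nu^3$ and $[6d+6]$ agree on objects. They are isomorphic by Subsection \ref{subsec A2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $F:\cT\to\cC(\cD)$ be induction along the inclusion of orbit categories. Restriction $F^*$ preserves perfect modules, because $F^*\pi X=\bigoplus_{j=0}^5\Theta^jX$ for $X\in\cD$. The inclusion of orbit categories splits as a map of bimodules, so each $Y\in\cT$ is a direct summand of $F^*FY$.

Put $\cV=\add F^*\cU$, with $\cU$ as in Theorem \ref{thm cluster}. It is generated by the objects $\Theta^jX_i$. The groups $\Hom^n$ between them are summands of the corresponding groups in $\cU$, so $\cV$ is $d$-rigid. Applying $F^*$ to a resolution of $FY$ shows that $\cV$ resolves $Y$. So $\cV$ is $d$-cluster tilting in $\cT$. It has no additive generator, since $\add F\cV=\cU$. By Lemma \ref{lem stable}, this proves the theorem for $K=\Q$.

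Let $K$ be algebraic over $\Q$. Each $(\Lambda_d\otimes K)$-module is defined over a finite separable extension of $\Q$. It is therefore a summand of $Y\otimes K$ for some $\Lambda_d$-module $Y$. So $\add(\cV\otimes K)$ is $d$-rigid and resolves every object. It has infinitely many indecomposable objects, because non-isomorphic indecomposable $\Lambda_d$-modules have no common summand after base change.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By \cite[Thm.\ 3.16]{Jas16}, the category $\cM$ is $d$-abelian. It contains the projective generator and injective cogenerator $\Lambda_d$. The properties denied in ii) and iii) are each equivalent to the existence of an additive generator, by \cite{EN19} and \cite{DN21} respectively.
\end{proof}

\section{Uncountable fields}\label{sec unc}

\begin{proof}[Proof of Theorem \ref{thmA'}]
We work over $K$ and put $m=2d+1$. By Lemma \ref{lem stable}, the stable category $\cT$ is the triangulated hull of $D^b(\coh\X^m)/[6d+6]$. Each $V\in\cT$ has an underlying periodic complex $\widetilde V$ with coherent cohomology, and $\Hom_\cT(C,V)=\Hom(C,\widetilde V)$ for $C\in D^b(\coh\X^m)$.

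Suppose that $\cV\subseteq\cT$ is $d$-cluster tilting. A module without self-extensions has an open orbit in its module variety. By this fact and the Noether--Deuring theorem, there are finitely many such modules of each dimension. So $\cV$ has countably many objects $V$ up to isomorphism.

As $K$ is uncountable, there is a $K$-point $x$ in the non-stacky locus of $\X^m$ at which the cohomology sheaves of all the $\widetilde V$ are locally free. Over the local ring $R$ at $x$, each $\widetilde V$ is then a sum of shifts of $R$.

The groups $\Ext^i_R(K_x,R)$ vanish for $i\neq m$, where $K_x$ is the skyscraper sheaf. So each $\xi\in\Ext^1(K_x,K_x)$ acts as zero on $\bigoplus_i\Hom^i_\cT(K_x,V)$, for every $V\in\cV$. By induction on the number of factors, a product of $d$ such classes acts as zero on maps from shifts of $K_x$ to $\cV[1-d]*\cdots*\cV$.

By Lemma \ref{lem ct}, the subcategory $\cV$ resolves $K_x$. So every such product vanishes in $\cT$, and hence in $D^b(\coh\X^m)$. But $\Ext^*(K_x,K_x)$ is an exterior algebra on $m\geq d$ generators of degree one. This is a contradiction.
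\end{proof}

\section{Questions}\label{sec q}

\begin{problem}
Theorem \ref{thmA'} concerns only the algebras $\Lambda_d$. For $d\geq2$, does every $d$-cluster tilting subcategory over a finite dimensional $\mathbb C$-algebra have an additive generator?
\end{problem}

\begin{problem}
The proof of Lemma \ref{lem embed} uses rational stable homotopy theory. Is there an analogue of Theorem \ref{thmA} over finite fields for every $d$?
\end{problem}

\begin{problem}
Can the algebra in Theorem \ref{thmA} be replaced by one of global dimension $d$? This would provide new $(d+2)$-angulated categories to which the truncation construction of \cite{JS25} could be applied.
\end{problem}

\end{document}
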